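\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem $\mathbf{1'}$}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Nil}{\mathrm{Nil}}

\title{Foliations with exactly one non-compact leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
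\maketitle

\begin{abstract}
We construct a $C^\infty$ flow without fixed points on a closed $6$-manifold such that every orbit but one is a circle. It follows that, in every leaf dimension and every codimension $q\ge5$, a smooth foliation of a closed manifold can have any prescribed finite number of non-compact leaves. This answers questions of Hurder and Vogt. In codimensions $1$ and $2$ the number of non-compact leaves is zero or uncountable, by theorems of Haefliger and Vogt. Codimensions $3$ and $4$ remain open.

\medskip\noindent
{\bf AMS Classification}\quad 57R30; 37C27

\noindent
{\bf Keywords}\quad Non-compact leaves, periodic orbits, cellular set, plug
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

How few non-compact leaves can a foliation of a compact manifold have, if it has any? S.~Hurder asked whether their number can be one, or finite, or countably infinite, and whether the class of differentiability matters (\cite{L}, Problem A.3.1).

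The known theorems all say that there must be many. In codimension $1$ the non-compact leaves form an open set, by a result of Haefliger \cite{Hae}. Vogt \cite{Vo3} proved that a foliation of codimension $2$ on a compact manifold is a Seifert fibration or has uncountably many non-compact leaves. He obtained the same alternative in any codimension for oriented $C^1$-foliations admitting a closed form with positive integral over every compact leaf. His proofs extend the methods of \cite{Ep} and \cite{EMS} for foliations with all leaves compact. On the side of examples, the union of the non-compact leaves can have dimension only one more than the leaves (\cite{R} and \cite{Vo3}, Section~1), and Payne \cite{P} gave further examples in which it has measure zero.

Vogt left two existence questions open. Is there a foliation of codimension at least $3$ on a compact manifold whose set of non-compact leaves is non-empty and countable? And can the closure of the union of the non-compact leaves be non-empty and have the same dimension as a leaf (\cite{Vo3}, Question 1.3)? We know of no earlier answer to either question. We show that both answers are yes.

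\begin{thmA}
For all $p\ge1$ and $q\ge5$ there is an oriented $C^\infty$-foliation of dimension $p$ and codimension $q$ on a closed connected manifold with exactly one non-compact leaf. The closure of this leaf is its union with one compact leaf, and so has dimension $p$.
\end{thmA}

\begin{thmB}
For all $p\ge1$, $q\ge5$ and $k\ge1$ there is an oriented $C^\infty$-foliation of dimension $p$ and codimension $q$ on a closed connected manifold with exactly $k$ non-compact leaves. If $q\ge6$ and $C\subset S^{q-5}$ is any closed set, there is one whose non-compact leaves form a product family $L\times C$. In particular, their number can be countably infinite.
\end{thmB}

Thus Vogt's first theorem does not extend to any codimension $q\ge5$, and the homological hypothesis of his second theorem cannot be dropped. Both of our theorems are deduced from a single flow.

\begin{thmC}
Let $M$ be the mapping torus of complex conjugation on $S^5\subset\C^3$. There is a nowhere vanishing $C^\infty$ vector field on $M$ all of whose orbits are circles, with exactly one exception. The exceptional orbit converges to the same closed orbit in both time directions.
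\end{thmC}

The proof has two parts. First we construct a vector field $X$ on $S^5$ and a compact set $K$, made up of closed orbits of $X$, whose complement is diffeomorphic to $\R^5$. Such a set is cellular: each of its neighborhoods contains a ball containing it. We use two known ways of making closed orbits arbitrarily long, that of Thurston (see \cite{Su}) and that of Epstein and Vogt \cite{EV}. The complement of $K$ is an increasing union of invariant homotopy circles, each null-homotopic in the next. This idea comes from Vogt's foliations of Euclidean spaces by compact leaves \cite{Vo1}, \cite{Vo2}.

Next consider $X+g\,\pa_t$ on $S^5\times\R$, where $g\ge0$ vanishes exactly on $K\times\{0\}$. The orbits in $\{t>0\}$ which do not cross the level $t=0$ are parametrized by $K$. Near $K\times\{0\}$ the coordinate $t$ changes very slowly, so a small perturbation has a long time in which to act. We show that $C^\infty$-small perturbations can imitate an isotopy which shrinks $K$. A convergent sequence of them, in the spirit of the method of Anosov and Katok \cite{AK}, leaves just one orbit which does not cross. The other orbits are closed up by the mirror symmetry of Wilson's plug \cite{W}.

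We do not settle codimensions $3$ and $4$. Our set $K$ needs four dimensions for the mechanism of \cite{EV}, and a fifth to accommodate infinitely many copies of it. The real analytic case also remains open.

Section~\ref{sec:cell} constructs $X$ and $K$. Section~\ref{sec:drift}, which is independent of it, shows which diffeomorphisms can be imitated by small perturbations. Section~\ref{sec:shrink} applies this to $K$, and Section~\ref{sec:limit} proves the theorems.

Manifolds, functions and vector fields are $C^\infty$. The time-$\tau$ map of a vector field $V$ is written $V^\tau$. A fixed point does not count as a circle or a closed orbit.

\section{A cellular set consisting of closed orbits}\label{sec:cell}

Let $Y=S^5=((\C^2\times\C)\sm\{0\})/\R_{>0}$, with the round metric and with homogeneous coordinates $z=(z_1,z_2)$ and $w$. Let $\sigma$ be complex conjugation. The rotations of $z_1$ and $z_2$ define an action of $T^2$ with generators $\pa_1,\pa_2$. We write $\varphi=(\varphi_1,\varphi_2)$ for the arguments of $z_1,z_2$, and $\xi\cdot\pa=\xi_1\pa_1+\xi_2\pa_2$ for $\xi\in\R^2$. Put $R=\pa_1+\pa_2$, and let $\Theta$ generate the rotation of $w$.

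\begin{prop}\label{prop:cell}
There are a vector field $X$ on $Y$ and a compact $X$-invariant set $K$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\sigma_*X=-X$ and $\sigma K=K$.
\item[\rm(ii)] Every orbit in $K$ is a circle.
\item[\rm(iii)] Every orbit in $O=Y\sm K$ has compact closure in $O$.
\item[\rm(iv)] $O$ is diffeomorphic to $\R^5$.
\item[\rm(v)] The region $2\sqrt2\,|z|<|w|<4|z|$ lies in $K$, and $X=R$ there.
\end{itemize}
\end{prop}

We obtain $X$ from $R$ in three steps.

\medskip\noindent
{\bf Step 1: removing the zeros of $R$.}\quad
This step is an adaptation of Thurston's example. Identify $\{w\ne0\}$ with $\C^2\times S^1$ by normalizing $w=e^{i\theta}$. The Hopf map $\C^2\to\R^3$ is the orbit map of $R$, and conjugation induces a reflection of $\R^3$. Choose a small solid torus of revolution in $\R^3$ which has $0$ in its interior and the mirror as its equatorial plane. In angular coordinates on its boundary the reflection is $(\alpha_1,\alpha_2)\mapsto(\alpha_1,-\alpha_2)$. The preimage $\Nil\subset\C^2$ of the boundary is a principal circle bundle with Euler number $\pm1$. Choose a bicollar
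\[
\Nil\times(-1,1)\times S^1\subset Y
\]
of $\Nil\times S^1$, compatible with $R$, $\Theta$ and $\sigma$, whose middle coordinate $r$ increases towards the inside. We take everything so small that the collar and the inside lie in $\{|w|>4|z|\}$.

Give $\Nil$ a connection whose curvature is a constant, necessarily non-zero, multiple of $d\alpha_1\wedge d\alpha_2$. By averaging we may assume that $\sigma$ changes the sign of the connection form. The horizontal lifts $E_1,E_2$ of the coordinate fields then satisfy $\sigma_*E_1=E_1$ and $\sigma_*E_2=-E_2$. In time $2\pi$ an orbit of $\Theta+a(\sin\theta\,E_1+\cos\theta\,E_2)$ projects to a circle of radius $a$ in the $(\alpha_1,\alpha_2)$-plane. It therefore ends at its starting point rotated along $R$ through $-\kappa a^2$, for a constant $\kappa\neq0$. Replacing $\alpha_1$ by $-\alpha_1$ if necessary, we have $\kappa>0$.

Let $a=a(r)\geq 0$ be a function on $(0,1)$ which equals $e^{1/r}$ near $0$ and vanishes for $r\ge1/2$. On $\{0<r<1\}$ replace $R$ by
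\[
\frac{\Theta+a(\sin\theta\,E_1+\cos\theta\,E_2)+\kappa a^2R}{1+\kappa a^2},
\]
and further inside replace it by $\Theta$. The displayed field agrees with $R$ to infinite order at $r=0$, and its numerator has a $2\pi$-periodic flow. We obtain a vector field on $Y$ which is reversed by $\sigma$ and all of whose orbits are circles.

\medskip\noindent
{\bf Step 2: changing the rotation vector.}\quad
Identify $\{z\ne0\}$ with $S^3\times\R^2$ by normalizing $|z|=1$ and writing $w=s+iu$. Put $\nu=|z_2|^2$. Choose a function $\mu(s,u)$, even in $u$ and with compact support in $(-1,1)^2$, such that $\mu=1$ near $[-\frac23,0]\times\{0\}$ and $\mu=3$ near $[-\frac23,0]\times\{\pm\frac12\}$. Choose $\omega(\nu)$ equal to $0$ for $\nu\le\frac13$ and to $1$ for $\nu\ge\frac23$. On $S^3\times(-1,1)^2$ replace $R$ by $\xi\cdot\pa$, where
\[
\xi=\bigl(1-\mu\,\omega(\nu),\ 1-\mu\,\omega(1-\nu)\bigr).
\]
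Call the resulting field on $Y$ $X_0$. It is reversed by $\sigma$. In $S^3\times(-1,1)^2$ it equals $\pa_1$ where $z_2=0$ and $\pa_2$ where $z_1=0$.

Introduce a new coordinate $x>0$ in place of $s$ by
\[
s=1-(1+e^{-x})\,e^{-x\nu(1-\nu)}.
\]
We have $\pa s/\pa x>0$. As $x$ runs through $(0,\infty)$, the value $s$ runs through $(-1,1)$ if $0<\nu<1$, and through $(-1,0)$ if $\nu\in\{0,1\}$. So $(z,x,u)$ are coordinates on a $T^2$-invariant open set
\[
\Omega=S^3\times(0,\infty)\times(-1,1)\subset Y .
\]
A point with $|s|,|u|<1$ which is not in $\Omega$ has $z_1=0$ or $z_2=0$. Hence every orbit of $X_0$ in $Y\sm\Omega$ is a circle.

\medskip\noindent
{\bf Step 3: closing the orbits near $x=1,2,\dots$}\quad
For $n\ge1$ let $I_n=[n-\frac13,n+\frac13]$, and let $G_n$ be the subset of $\Omega$ where $x\in I_n$ and $0<\nu<1$. We describe the construction for odd $n$. For even $n$ interchange $z_1$ and $z_2$ throughout. Put $\Lambda=(1,0)$ and
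\[
\zeta=\rho e^{i\vartheta}=\log\frac{1-\nu}{\nu}-\tau_n+i\tan\frac{\pi u}2 .
\]
Then $(\varphi,x,\zeta)$ identifies $G_n$ with $T^2\times I_n\times\C$, and $\sigma(\varphi,x,\zeta)=(-\varphi,x,\bar\zeta)$. For $x\in I_n$ and $\nu\in\{0,1\}$ we have $-\frac23<s<0$. So we can choose the constant $\tau_n$ so large that $\xi=\Lambda$ on a neighborhood of $I_n\times[0,\infty)$ in $I_n\times\C$. Fix a function $\chi(x)$ which is $1$ for $|x-n|\le\frac18$ and $0$ for $|x-n|\ge\frac14$.

The next lemma is a version of the mechanism of \cite{EV}: a point moves slowly round a circle in the orbit space of $T^2$, and its fast rotations almost cancel.

\begin{lem}\label{lem:wall}
There is a vector field $P_n$ on $Y$ with $\|P_n\|_{C^n}<2^{-n}$ and $\sigma_*P_n=-P_n$ which has the following properties.
\begin{itemize}
\item[\rm(a)] $P_n$ vanishes outside $G_n\cap\{|x-n|\le\frac14\}$, and it annihilates $x$ and $\rho^2$.
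\item[\rm(b)] There are compactly supported functions $\chi_j(\rho)$, equal to $1$ on intervals exhausting $[0,\infty)$, such that $\chi_jP_n\to P_n$ in the $C^\infty$ topology on $Y$.
\item[\rm(c)] There are an integer $k>0$, a positive function $m_n(x,\zeta)$ and a map $\psi\colon I_n\times\C\to\R^2$ with $\psi(x,\bar\zeta)=-\psi(x,\zeta)$ such that, in the coordinates $(\varphi-\psi,x,\zeta)$ on $G_n$,
\[
X_0+P_n=m_n\,(\pa_\vartheta+k\Lambda\cdot\pa)\qquad\text{for }|x-n|\le\tfrac18 .
\]
\end{itemize}
\end{lem}

\begin{proof}
For a function $f$ on $I_n\times\C$ let $\langle f\rangle$ be its mean over the circles on which $x$ and $\rho$ are constant. Call $f$ even if $f(x,\bar\zeta)=f(x,\zeta)$.

For large $\rho$ each of these circles meets the interiors of the three sets on which $\xi$ equals $(1,1)$, $(1,-2)$ and $(-2,1)$. To see this, look at $\zeta=i\rho$ and at the two points with $u=\frac12$. The three vectors span $\R^2$ and have sum zero. Hence there are $\rho_0$ and a positive even function $d_0$ with
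\[
\langle d_0\xi\rangle=0\qquad\text{for }\rho\ge\rho_0 .
\]
Indeed, locally in $(x,\rho)$ one can take $1$ plus a positive combination of three bump functions of $\vartheta$. These local solutions are patched by a partition of unity in $(x,\rho)$ and then symmetrized.

Choose even functions $d_1,d_2\ge0$, positive on $I_n\times[0,\infty)$ and supported where $\xi=\Lambda$, with $d_1>0$ on the support of $d_2$. Dividing by their means, we may assume $\langle d_1\rangle=\langle d_2\rangle=1$. For $\eps>0$ and a positive function $c(\rho)$ equal to $1$ on $[0,\rho_0]$ put
\[
d=\eps d_0+c\,d_1,\qquad \xi'=\xi-\eps\,\langle d_0\xi\rangle\,\frac{d_2}{d},\qquad
P_n=\chi(x)\Bigl((\xi'-\xi)\cdot\pa+\frac{c}{kd}\,\pa_\vartheta\Bigr).
\]
Then $\langle d\xi'\rangle=c\Lambda$. We choose $\eps$, $c$ and $k$ in this order.

The difference $\xi'-\xi$ is supported in the compact set $\{\rho\le\rho_0\}\cap\operatorname{supp}d_2$, on which $c=1$ and $d_1>0$. It does not depend on $c$, and it tends to $0$ in $C^\infty$ as $\eps\to0$. Fix $\eps$ so that the first term of $P_n$ has $C^n$-norm less than $2^{-n-1}$.

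Let $\beta_0,\beta_1,\dots$ be a locally finite partition of unity on $[0,\infty)$ with compact supports, such that only consecutive supports meet and $\beta_0=1$ on $[0,\rho_0]$. Take $c=\sum c_j\beta_j$ with $c_0=1$ and $c_j>0$. The field $\beta_j\chi\,(c/d)\,\pa_\vartheta$ has compact support in the interior of $G_n$. For $j\ge2$ its $C^j$-norm on $Y$ is less than $2^{-j}$ if $c_{j-1},c_j,c_{j+1}$ are small enough. We choose all $c_j$ accordingly. The sum of these fields then converges in $C^\infty$. So $P_n$, extended by zero, is smooth on $Y$, and (b) holds with $\chi_j=\beta_0+\dots+\beta_j$. For large $k$ we get $\|P_n\|_{C^n}<2^{-n}$. Property (a) is clear, and $\sigma$ reverses $P_n$ because all coefficients are even.

Put $m_n=c/(kd)$ and $F=\xi'/m_n$, so that $\langle F\rangle=k\Lambda$. Where $\chi=1$ we have $X_0+P_n=m_n(\pa_\vartheta+F\cdot\pa)$. The map
\[
\psi(x,\zeta)=\frac1{2\pi}\int_0^{2\pi}(\tau-\pi)\,F(x,e^{i\tau}\zeta)\,d\tau
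\]
is smooth, changes sign under $\zeta\mapsto\bar\zeta$, and satisfies $\pa_\vartheta\psi=F-k\Lambda$. This gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cell}]
Put $X=X_0+\sum_{n\ge1}P_n$. The series converges in $C^\infty$. Let $\eta_n\colon G_n\to\R/2\pi\mathbb Z$ be $\varphi_2-\psi_2$ for odd $n$ and $\varphi_1-\psi_1$ for even $n$. By (c), the \emph{wall}
\[
W_n=\{x=n,\ \eta_n=0\}\subset G_n
\]
is a union of closed orbits of $X$. For $n\ge0$ let $S_n$ be the set of points of $\Omega$ with $n-\frac13\le x\le n+\frac43$ and with $z_1=0$ if $n$ is even, $z_2=0$ if $n$ is odd. Then $S=\bigcup S_n$ is closed in $\Omega$ and consists of closed orbits. For $n\geq1$ the part of $\Omega\sm S$ with $x\in I_n$ is exactly $G_n$. So
\[
K=(Y\sm\Omega)\cup S\cup\bigcup_{n\ge1}W_n
\]
is compact, and (i), (ii) and (v) hold.

An orbit in $O$ outside the sets $G_n$ lies in a $T^2$-orbit contained in $O$. An orbit in $G_n$ with $x\ne n$ lies in a compact level set of $(x,\rho)$, which is contained in $O$. An orbit in $G_n$ with $x=n$ is a circle. This proves (iii).

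We show next that $O$ is contractible. It is the union of the open sets
\[
C_n=O\cap\{n<x<n+1\}\quad(n\ge0),\qquad D_n=G_n\cap\{|x-n|<\tfrac18,\ \eta_n\ne0\}\quad(n\ge1).
\]
Moving $x$ to $n+\frac12$ retracts $C_n$ by deformation onto $\{z_1\ne0\}\times(-1,1)$ for even $n$, and onto $\{z_2\ne0\}\times(-1,1)$ for odd $n$. Let $n$ be odd. Then $\varphi_1$ is a homotopy equivalence to the circle on each of $C_{n-1}$, $D_n\cap C_{n-1}$, $D_n$ and $D_n\cap C_n$. The map $\varphi_2$ is a homotopy equivalence on $C_n$ and is null-homotopic on $D_n$. For even $n$ the indices are interchanged. In both cases, of the inclusions
\[
C_{n-1}\hookleftarrow D_n\cap C_{n-1}\hookrightarrow D_n\hookleftarrow D_n\cap C_n\hookrightarrow C_n
\]
the first three are homotopy equivalences and the last is null-homotopic. Put $O_n=O\cap\{x<n+1\}$, so that $O_n=O_{n-1}\cup D_n\cup C_n$. By induction, $C_n\hookrightarrow O_n$ is a homotopy equivalence and $O_{n-1}\hookrightarrow O_n$ is null-homotopic. Hence $O=\bigcup O_n$ is contractible.

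Finally, consider the diffeomorphism of $\Omega\sm S$ which is $\varphi\mapsto\varphi-\chi\psi$ on each $G_n$ and the identity elsewhere. It takes $W_n$ to $\{x=n,\ \varphi_2=0\}$ or to $\{x=n,\ \varphi_1=0\}$. Neither these sets nor $S$ involve $u$. So $O$ is diffeomorphic to $O'\times(-1,1)$ for a contractible open $4$-manifold $O'$. By a theorem of Stallings \cite{St}, a product of two contractible open smooth manifolds of positive dimensions is diffeomorphic to Euclidean space if its dimension is at least $5$. This proves (iv).
\end{proof}

Every compact subset of $O$ lies in a smoothly embedded closed ball in $O$, and by the disc theorem the complement of such a ball in $S^5$ is diffeomorphic to $\R^5$. Thus:
\begin{equation}\label{eq:ball}
\text{every neighborhood of $K$ contains an open set $D\supset K$ diffeomorphic to $\R^5$.}
\end{equation}

\section{Imitating diffeomorphisms by small perturbations}\label{sec:drift}

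In this section $Y$ is any closed Riemannian manifold of dimension at least $2$, $Z$ is a vector field on $Y$, and $A\subset Y$ is open and $Z$-invariant. For an open set $U$, let $\Vect(U)$ be the space of vector fields with compact support in $U$. Let $\Diff(U)$ be the group of end maps of isotopies which start at the identity and have compact support in $U$. We use the fragmentation lemma (\cite{B}, Chapter~2): if $U$ is a union of open sets $U_i$, then the groups $\Diff(U_i)$ generate $\Diff(U)$.

A vector field on $Y\times[a,c]$ has a \emph{horizontal part}, tangent to $Y$, and a \emph{vertical part}, the coefficient of $\pa_t$. If the vertical part is positive, following the orbits from $t=a$ to $t=c$ gives a diffeomorphism of $Y$, the \emph{holonomy}.

A \emph{speed} on $[a,b]$ is a function $g(t)$ which is positive on $[a,b)$ and vanishes to infinite order at $b$. For $a<c<b$, an \emph{$A$-modification} of $Z+g\pa_t$ on $[a,c]$ is a field
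\[
Z+V_t+\tilde g(t)\,\pa_t
\]
on $Y\times[a,c]$ which agrees with $Z+g\pa_t$ near $t=a$ and $t=c$, where $\tilde g>0$ and all $V_t$ are supported in one compact subset of $A$.

\begin{defn}
Let $\Gamma$ be a group of diffeomorphisms of $Y$ containing the flow of $Z$. A homeomorphism $h$ of $Y$ is \emph{attainable in $A$ modulo $\Gamma$} if the following holds. For every speed $g$ on any interval $[a,b]$, every $l$ and every $\eps>0$, there is an $A$-modification on some $[a,c]$ which is $\eps$-close to $Z+g\pa_t$ in the $C^l$-norm and has holonomy $f\circ h'$, where $f\in\Gamma$ and $h'$ is uniformly $\eps$-close to $h$. We write $\cG(A,\Gamma)$ for the set of all $h$ such that $fhf^{-1}$ is attainable for every $f\in\Gamma$.
\end{defn}

The factor $f$ records the effect of following $Z$ for a long time, which we do not try to control.

\begin{lem}\label{lem:comp}
Let $h_j\in\cG(A_j,\Gamma)$ for $1\le j\le k$, and let $g$, $l$, $\eps$ be given. There are $a=c_0<\dots<c_k<b$ and $A_j$-modifications on $[c_{j-1},c_j]$, each $\eps$-close to $Z+g\pa_t$ in $C^l$, such that the holonomy from $a$ to $c_j$ is $f_jh_j'$ with $f_j\in\Gamma$ and $h_j'$ uniformly $\eps$-close to $h_j\cdots h_1$. The set $\cG(A,\Gamma)$ is closed under composition, and contains every homeomorphism which is a uniform limit of its elements.
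\end{lem}

\begin{proof}
Suppose the holonomy up to $c_j$ is $f_jh_j'$. Apply the definition to $f_jh_{j+1}f_j^{-1}$ and the speed $g|_{[c_j,b]}$. This gives a holonomy $fe$ with $f\in\Gamma$ and $e$ as close to $f_jh_{j+1}f_j^{-1}$ as we wish. The total holonomy is $(ff_j)(f_j^{-1}ef_j)h_j'$. The first statement follows by induction and uniform continuity, and it implies closure under composition. The statement on limits is immediate from the definition.
\end{proof}

We use two basic modifications. Fix $g$, $l$ and $\eps$. Call a compact interval $J\subset(a,b)$ \emph{slow} if there is a function $0\le\beta\le1$, supported in its interior and equal to $1$ on a subinterval $J'$, with $\|\beta g\|_{C^l}<\eps/2$. Since $g$ is flat at $b$, the interval $[b-2\delta,b-\delta]$ is slow for all small $\delta$. Let $J$ be slow, let $\alpha(t)$ increase from $0$ to $1$ with $\alpha'$ supported in $J'$, and let $V\in\Vect(A)$.

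\medskip\noindent
{\bf(M1)}\quad Put $\tilde g=(1-\beta+\lambda\beta)g$ and $V_t=\tilde g\,\alpha'V=\lambda g\,\alpha'V$. \emph{However large $V$ is}, this modification is $\eps$-small when $\lambda>0$ is small. Its orbits satisfy $dy/dt=Z/\tilde g+\alpha'V$. Substituting $y=V^{\alpha(t)-1}(y')$, we see that the holonomy across $J$ is $f\circ V^1$, where $f$ is obtained by integrating the time-dependent field $(V^{1-\alpha(t)})_*Z/\tilde g(t)$ over $J$. If $V$ commutes with $Z$, then $f$ belongs to the flow of $Z$.

\medskip\noindent
{\bf(M2)}\quad Let $T(t)=\int_{\min J}^tdt'/g(t')$. Put $\tilde g=g$ and $V_t=\delta\,g\,\alpha'\,(Z^{T(t)})_*V$. The holonomy across $J$ is $Z^{T(\max J)}\circ V^\delta$. This modification is $\eps$-small when $\delta$ is small enough, depending on $J$ and $V$.

\medskip
So (M1) gives large motions which respect the flow, and (M2) gives tiny motions which need not. In the next proof the first kind is used to magnify the second. Call $A$ a \emph{periodic zone} if $Z$ has no zero in $A$ and $Z^{2\pi}$ is the identity on $A$. In that case put $\Gamma_A=\{Z^T:T\in\R\}$.

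\begin{prop}\label{prop:periodic}
If $A$ is a periodic zone, then $\Diff(A)\subset\cG(A,\Gamma_A)$.
\end{prop}

\begin{proof}
Write $\cG=\cG(A,\Gamma_A)$, and let $\fg$ be the set of $V\in\Vect(A)$ with $V^\tau\in\cG$ for all $\tau\in\R$. By Lemma~\ref{lem:comp} and the formula $(V+W)^\tau=\lim(V^{\tau/n}W^{\tau/n})^n$, the set $\fg$ is a linear subspace of $\Vect(A)$, closed under $C^\infty$ limits. It is invariant under the flows of its elements, so it is a Lie algebra. By (M1) it contains all fields in $\Vect(A)$ which commute with $Z$. Every element of $\Diff(A)$ is a uniform limit of products of flow maps. So it suffices to prove $\fg=\Vect(A)$, and this is a local problem.

By the slice theorem every orbit in $A$ has an invariant neighborhood $S^1\times_\Delta\R^d$, where $\Delta$ is a finite cyclic group acting orthogonally on $\R^d$. This is a vector bundle over the orbit. Let $E$ be its open unit disc bundle. Choose a function $0\le\beta_0\le 1$ on $[0,\infty)$ which is $1$ on $[0,\frac12]$ and positive exactly on $[0,1)$. The radial field $Q=-\beta_0(|v|)\,v$ commutes with $Z$. After a radial change of coordinates, $E$ is itself the whole vector bundle $S^1\times_\Delta\R^d$, and $Q^\tau$ is multiplication by $e^{-\tau}$. We use these coordinates from now on. For a section $\psi$ of $E$, let $T_\psi$ be fibrewise translation by $\psi$, extended by the identity outside $E$. This is a homeomorphism of $Y$, since a bounded displacement far out in a fibre is small in the metric of $Y$.

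We claim that $T_\psi\in\cG$. Let $V$ be the field $\beta_0(|v|)\psi$, tangent to the fibres, and let $\delta=e^{-\tau}$. Then $Q^{-\tau}V^\delta Q^\tau$ is the time-one map of $\beta_0(\delta|v|)\psi$, so it converges uniformly to $T_\psi$ as $\delta\to0$. Given $g$, $l$ and $\eps$, first fix three disjoint slow intervals $J_1<J_2<J_3$. The fields $(Z^T)_*V$ form a compact family, since the flow is periodic on $A$. Choose $\delta$ so small that $Q^{-\tau}V^\delta Q^\tau$ is $\eps$-close to $T_\psi$, and that (M2) on $J_2$ is $\eps$-small for every field of this family. Apply (M1) on $J_1$ with the field $\tau Q$. The holonomy from $a$ to the beginning of $J_2$ is then $Z^TQ^\tau$ for some $T$. Apply (M2) on $J_2$ with $(Z^T)_*V$, and (M1) on $J_3$ with $-\tau Q$. The total holonomy is $Z^{T'}Q^{-\tau}V^\delta Q^\tau$ for some $T'$. So $T_\psi$ is attainable. Its conjugates under $\Gamma_A$ are again translations, and the claim follows. Consequently $\fg\cap\Vect(E)$ is invariant under all $T_\psi$.

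Over a short open arc $I$ of the orbit write $E=I\times\R^d$, with coordinates $(\phi,v)$ and $Z=\pa_\phi$. Let $e_j=\pa/\pa v_j$. Put
\[
\fh=\{V\in\Vect(\R^d):\ \lambda(\phi)V\in\fg\ \text{ for all }\lambda\in C_c^\infty(I)\}.
\]
Using sections which are constant on the support of $\lambda$, we see that $\fh$ is invariant under translations of $\R^d$. A $\Delta$-invariant field $W\in\Vect(\R^d)$ defines a field on $E$ commuting with $Z$, hence an element of $\fg$. Therefore $[W,\fh]\subset\fh$. Differentiating $(T_{\tau\lambda e_1})_*W$ at $\tau=0$ shows also that $\pa W/\pa v_1\in\fh$. So $\fh$ contains non-zero fields with arbitrarily small support, together with all their translates.

Choose an open ball $B\subset\R^d$ which is moved off itself by every element of $\Delta$ acting non-trivially. Every field in $\Vect(B)$ is the restriction of a $\Delta$-invariant one. Hence $\fh\cap\Vect(B)$ is an ideal of $\Vect(B)$ without common zero. Such an ideal is all of $\Vect(B)$ (compare \cite{SP}). Indeed, near any point it contains a field equal to $e_1$ in suitable coordinates. Taking brackets with this field, we see that it contains fields with any prescribed germ there. For $f$ supported near the point, the identity
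\[
(1+\delta_{1j})\,fe_j=[fe_1,v_1e_j]+[e_j,v_1fe_1]
\]
then shows that it contains $fe_j$. By translation and a partition of unity, $\fh=\Vect(\R^d)$.

For $f\in C_c^\infty(B)$ choose a $\Delta$-invariant function $f_1\in C_c^\infty(\R^d)$ equal to $v_1$ near the support of $f$. Then $f_1Z\in\fg$, and
\[
[\lambda fe_1,f_1\pa_\phi]=\lambda f\,\pa_\phi-\lambda'f_1f\,e_1
\]
shows that $\lambda f\pa_\phi\in\fg$. By translation and a partition of unity this holds for all $f\in C_c^\infty(\R^d)$. The products $\lambda(\phi)f(v)$ span a dense subspace of $C_c^\infty(I\times\R^d)$, so $\fg\supset\Vect(I\times\R^d)$.
\end{proof}

We must also deal with regions where the flow is not periodic.

\begin{defn}
A \emph{fibred zone} is an invariant open set $A$ with a smooth map $\pi\colon A\to\R^j$ which is constant on the orbits of $Z$ and satisfies the following condition. There is a periodic zone $A^\circ\subset A$, which is a union of fibres of $\pi$, such that each point of $A$ can be carried into $A^\circ$ by finitely many flows which have compact support in $A$ and permute the fibres. In this case $\Gamma_A$ is the group of diffeomorphisms of $Y$ which preserve each fibre and agree on $Y\sm A$ with some $Z^T$. A \emph{zone} is a periodic or a fibred zone.
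\end{defn}

\begin{prop}\label{prop:zone}
If $A$ is a zone, then $\Diff(A)\subset\cG(A,\Gamma_A)$.
\end{prop}

\begin{proof}
Let $A$ be fibred, and write $\cG=\cG(A,\Gamma_A)$. The group $\Gamma_A$ preserves $A^\circ$ and so normalizes $\Diff(A^\circ)$. By Proposition~\ref{prop:periodic}, $\Diff(A^\circ)\subset\cG$.

Suppose the flow of $V\in\Vect(A)$ permutes the fibres. Then it normalizes $\Gamma_A$. Each field $(V^\tau)_*Z$ annihilates $\pi$ and equals $Z$ outside the support of $V$. So the factor $f$ in (M1) lies in $\Gamma_A$, and the holonomy of that modification lies in the coset $\Gamma_AV^1$. This coset contains all $\Gamma_A$-conjugates of $V^1$. Hence $V^1\in\cG$, and likewise $V^\tau\in\cG$ for all $\tau$.

If $e$ is a product of such flow maps, it follows that $\Diff(e^{-1}A^\circ)=e^{-1}\Diff(A^\circ)\,e\subset\cG$. The sets $e^{-1}A^\circ$ cover $A$, so the fragmentation lemma finishes the proof.
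\end{proof}

\section{Shrinking the cellular set}\label{sec:shrink}

We return to $Y=S^5$ and the notation of Section~\ref{sec:cell}. Let $\gamma$ be the orbit of $R$ through $z=(1,0)$, $w=3$. It is $\sigma$-invariant. A \emph{tube} is an open metric neighborhood $N$ of $\gamma$ whose closure lies in the region of Proposition~\ref{prop:cell}(v). We write $N'$ for the tube of half the radius. Tubes lie in $K$, and $X=R$ on them. We call the isometries $R^T$ \emph{rotations}.

\begin{lem}\label{lem:zones}
Let $N$ be a tube. Every neighborhood of $K$ contains an $X$-invariant open set $U\supset K$ with the following property. There are vector fields $X'$ arbitrarily $C^\infty$-close to $X$, and for each of them a positive function $m$ on $Y$, such that:
\begin{itemize}
\item[\rm(a)] $X'-X$ has compact support in $U$, and $X'=R$ and $m=1$ on $N$;
\item[\rm(b)] $U$ is a finite union of zones $A_0=N,A_1,A_2,\dots$ for $Z=X'/m$, and $A_i\cap N'=\emptyset$ for $i\ge1$;
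\item[\rm(c)] every group $\Gamma_{A_i}$ preserves every $A_j$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that the given neighborhood is $Y\sm C$, with $C\subset O$ compact. Call a subset of $\Omega$ \emph{full} if it is $T^2$-invariant and contains with $(z,x,u)$ all points $(z,x,u')$ with $|u'|\le|u|$. Since $S$ is $T^2$-invariant and does not involve $u$, the set $C$ lies in a compact full subset of $\Omega\sm S$. The sets $G_n\cap\{\rho\le\text{const}\}$ are compact and full too. Adding finitely many of them, we find $n_0$, $\rho_1$ and a compact full set $C^*$ with $C\subset C^*\subset\Omega\sm S$ and
\[
C^*\cap G_n=G_n\cap\{\rho\le\rho_1\}\quad(n\le n_0),\qquad C^*\cap G_n=\emptyset\quad(n>n_0).
\]
For $n\le n_0$ let $U_n$ be the set of points of $G_n$ which satisfy $|x-n|<\delta$, $\rho<\rho_1+1$, and at least one of $|\eta_n|<\delta$ and $\rho>\rho_1$. Since $C$ misses the walls, we can choose $\delta<\frac18$ so that these sets miss $C$. Then
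\[
U=(Y\sm C^*)\cup U_1\cup\dots\cup U_{n_0}
\]
is open and $X$-invariant, and $K\subset U\subset Y\sm C$.

By Lemma~\ref{lem:wall}(b) we can approximate $X$ as well as we like by a field
\[
X'=X_0+\sum_{n\le n_1}\chi^{(n)}(\rho)P_n ,
\]
where $n_1\ge n_0$, and each $\chi^{(n)}$ has compact support and equals $1$ for $\rho\le\rho_1+1$. The support of $X'-X$ misses $C^*$. Choose $\rho_2$ beyond the supports of all $\chi^{(n)}$. For $n\le n_1$ define subsets of $G_n$ by
\[
\Pi_n=\{|x-n|<\tfrac18,\ \rho<\rho_1+1\},\qquad\Sigma_n=\{|x-n|\le\tfrac14,\ \rho\le\rho_2\}.
\]
Let $m>0$ be equal to $m_n$ on $\Pi_n$ and to $1$ outside the sets $\Sigma_n$. Then (a) holds, $Z=X_0$ outside the sets $\Sigma_n$, and each $\Pi_n$ is a periodic zone by Lemma~\ref{lem:wall}(c). We use the following zones.

\begin{itemize}
\item[(1)] The periodic zones are the tube $N$; the sets $U_n\subset\Pi_n$; the region inside the hypersurface $r=\frac12$ of Step~1, where $Z=\Theta$; and the region outside the hypersurface $r=0$ with $\overline{N'}$ and $\{|s|,|u|\le1\}$ removed, where $Z=R$.

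\item[(2)] The collar of Step~1 is a fibred zone, with $\pi=r$ and $A^\circ=\{r<0\}$. Points are moved into $A^\circ$ by fields $\beta(r)\pa_r$.

\item[(3)] The set $\{|s|,|u|<2\}\sm(C^*\cup\bigcup\Sigma_n)$ is a fibred zone, with $\pi=(\nu,s,u)$ and $A^\circ$ its part where $|u|>1$. The fibres are the $T^2$-orbits. The removed set is full, so from any point of the zone one can increase $|u|$ beyond $1$ without leaving the zone. This motion is achieved by a field $\beta(\nu,s,u)\pa_u$.

\item[(4)] For $n\le n_1$, the set $A=(G_n\cap\{|x-n|<\frac13,\ \rho<\rho_2+1\})\sm C^*$ is a fibred zone, with $\pi=(x,\rho^2)$ and $A^\circ=A\cap\Pi_n$. Points are moved into $A^\circ$ by fields $\beta(x,\rho^2)\pa_x$ and $\beta(x,\rho^2)\rho\,\pa_\rho$.
\end{itemize}

These sets are $Z$-invariant, their union is $U$, and only $N$ meets $N'$. This is (b).

For (c) it suffices that each zone meets each fibred zone in a union of fibres of the latter. The other zones meet the collar in $\{r<0\}$, in $\{r>\frac12\}$, or not at all. The sets $U_n$ miss zone (3), and all other zones meet it in $T^2$-invariant sets. A zone $A$ of type (4) meets zone (3) in $A\sm\Sigma_n$. If $n\le n_0$, it meets $U_n$ in $\{|x-n|<\delta,\ \rho_1<\rho<\rho_1+1\}$. It meets no other zone.
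\end{proof}

Choose a $\sigma$-invariant function $g_0\ge0$ on $Y$ which has zero set $K$ and vanishes to infinite order on $K$. On $Y\times\R$ put
\[
g(y,t)=g_0(y)+e^{-1/t^2},\qquad \cX_0=X+g\,\pa_t .
\]

\begin{prop}\label{prop:shrink}
Let a tube $N$, a neighborhood $V$ of $K$, an integer $l$ and $\eps>0$ be given. For all sufficiently small $\delta>0$, and for every open ball $B\subset Y$ with center on $\gamma$, there is a vector field $\cX$ on $Y\times\R$ such that:
\begin{itemize}
\item[\rm(i)] $\cX-\cX_0$ has compact support in $V\times(\delta,2\delta)$ and $C^l$-norm less than $\eps$, and the vertical part of $\cX$ is positive for $t>0$;
\item[\rm(ii)] the holonomy from $\delta$ to $2\delta$ maps $K$ into $B$;
\item[\rm(iii)] the orbit of some point of $\gamma\times\{\delta\}$ stays in $N\times\R$ while $\delta\le t\le2\delta$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a cut-off function $\chi(y,t)=\chi_1(y)\chi_2(t)$ with values in $[0,1]$ and with derivatives of order $j$ of size $O(\delta^{-j})$. We require $\chi_1=1$ on the $\delta$-neighborhood of $K$ and $\chi_1=0$ outside the $3\delta$-neighborhood. We require $\chi_2$ to have compact support in $(\delta,2\delta)$ and to equal $1$ on $[\frac43\delta,\frac53\delta]$. Since $g$ is flat on $K\times\{0\}$, for all small $\delta$ we have $\|\chi g\|_{C^l}<\eps/2$ and $\operatorname{supp}\chi_1\subset V$. Fix such a $\delta$, and apply Lemma~\ref{lem:zones} to the $\delta$-neighborhood of $K$.

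Put $a=\frac43\delta$, $b=\frac32\delta$ and $g_1(t)=\mu\,e^{-1/(t-b)^2}$, with a constant $\mu>0$. The field we seek will have the form
\[
\cX=(1-\chi)\cX_0+\chi\,m\,\cZ .
\]
For $\cZ=Z+g_1\pa_t$ we have
\[
\cX-\cX_0=\chi(X'-X)-\chi g\,\pa_t+\chi m g_1\pa_t .
\]
Choose first $X'$ and then $\mu$ so that this has $C^l$-norm less than $\eps$. The bound persists under small changes of $\cZ$. We shall change $\cZ$ by $A_i$-modifications on an interval $[a,c]$ with $c<b$, and then make its vertical part positive near $b$.

After such changes the horizontal part of $\cX$ still equals $X$ outside a compact subset of $U$. Hence $U\times\R$ is invariant. On $U\times[a,c]$ the fields $\cX$ and $\cZ$ have the same orbits. On $N$, and for $t\notin(a,c)$, the field $\cX$ is $R$ plus a function of $t$ times $\pa_t$, so its holonomy there consists of rotations.

Let $H$ be the holonomy of $\cX$ from $\delta$ to $a$, which is already determined. It preserves $U$ and $\gamma$. Fix $y_1\in\gamma$, and $\eps_1>0$ with $2\eps_1$ less than the radii of $B$ and $N'$. By \eqref{eq:ball}, $H(K)$ lies in an open subset of $U$ diffeomorphic to $\R^5$, and we may take $y_1\in H(K)$ as its origin. A radial contraction, cut off near the origin and near infinity, gives $h\in\Diff(U\sm\{y_1\})$ which maps $H(K)$ into the $\eps_1$-ball about $y_1$. By fragmentation,
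\[
h=h_k\cdots h_1,\qquad h_j\in\Diff(A_{i(j)}\sm\{y_1\}).
\]

Let $\Gamma$ be generated by the groups $\Gamma_{A_i}$. By Lemma~\ref{lem:zones} it acts on $N'$ by rotations and preserves each $A_i$. So it normalizes each $\Diff(A_i)$, and Proposition~\ref{prop:zone} gives $h_j\in\cG(A_{i(j)},\Gamma)$. Apply Lemma~\ref{lem:comp} with the speed $g_1$ on $[a,b]$. We obtain arbitrarily small modifications of $\cZ$ on intervals $[c_{j-1},c_j]$ such that the holonomy from $a$ to $c_j$ is $f_jh_j'$, with $f_j\in\Gamma$ and $h_j'$ uniformly $\eps_1$-close to $h_j\cdots h_1$. Put $c=c_k$.

All $h_j$ fix $y_1$, so the orbit through $(y_1,a)$ lies in $N'$ at each level $c_j$. During an $A_0$-modification it stays in $A_0=N$. During any other modification it stays in $N'$, where the horizontal part is $R$. This gives (iii). Moreover, the holonomy from $\delta$ to $c$ maps $K$ into the ball of radius $2\eps_1$ about $f_k(y_1)\in\gamma$.

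Finally add $\lambda\beta(t)\pa_t$ to $\cZ$, where $\lambda>0$, and $\beta\ge0$ is supported in $(c,\frac53\delta)$ with $\beta(b)>0$. For small $\lambda$, (i) holds. On $N$ the holonomy from $c$ to $2\delta$ is a rotation. Its angle depends continuously on $\lambda$ and tends to infinity as $\lambda\to0$. So for some arbitrarily small $\lambda$ it takes $f_k(y_1)$ to the center of $B$. This gives (ii).
\end{proof}

\section{The limit flow and the proofs of the theorems}\label{sec:limit}

\begin{prop}\label{prop:limit}
There are a vector field $\cX$ on $Y\times[0,1]$ and a point $y_*\in Y$ such that:
\begin{itemize}
\item[\rm(i)] $\cX=\pa_t$ near $t=1$, the vertical part of $\cX$ is positive for $t>0$, and $\cX$ agrees with $X+g_0\pa_t$ to infinite order along $t=0$;
\item[\rm(ii)] for $y\ne y_*$ the backward orbit of $(y,1)$ reaches $O\times\{0\}$;
\item[\rm(iii)] the backward orbit of $(y_*,1)$ stays in $\{t>0\}$ and has limit set $\gamma\times\{0\}$.
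\end{itemize}
\end{prop}

\begin{proof}
Start with a field which satisfies (i) and equals $\cX_0$ for $t\le\delta_0=\frac12$. Choose tubes $N_j$ with radii tending to $0$. For $j=1,2,\dots$ we change the field on $Y\times(\delta_j,2\delta_j)$, where $2\delta_j<\delta_{j-1}$, by Proposition~\ref{prop:shrink} with $N=N_j$, $l=j$ and $\eps=2^{-j}$. Let $\Phi_j$ be the resulting holonomy from $\delta_j$ to $1$; later changes do not affect it. Along the way we choose open sets $B_j\subset Y$ with
\[
\Phi_j(K)\subset B_j .
\]
For $j=1$ take $B_1=Y$ and any $V$ and $B$. Suppose the $j$th change has been made.

The backward orbit of a point of $(Y\sm B_j)\times\{1\}$ meets the level $\delta_j$ in $O$. From there on it projects to an orbit of $X$ in $O$. By Proposition~\ref{prop:cell}(iii), $g_0$ has a positive lower bound on that orbit. So the backward orbit reaches $O\times\{0\}$ in finite time, and transversally. The union $Q_j$ of all these orbit segments is therefore compact, and it misses $K\times[0,\delta_j]$. Choose a neighborhood $V$ of $K$ such that $V\times[0,\delta_j]$ misses $Q_j$.

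By Proposition~\ref{prop:shrink}(iii) there is $y_j\in\gamma$ such that the orbit through $(y_j,\delta_j)$ stays over $N_j$ for $\delta_j\le t\le2\delta_j$. It continues to do so up to $t=\delta_{j-1}$, because $N_j$ is $X$-invariant. Choose an open ball $B_{j+1}$ about $\Phi_j(y_j)$, of radius less than $2^{-j}$ and with closure in $B_j$, so small that
\begin{equation}\label{eq:tube}
\text{every orbit through $B_{j+1}\times\{1\}$ lies over $N_j$ for $\delta_j\le t\le\delta_{j-1}$.}
\end{equation}
Now choose $\delta_{j+1}<\delta_j/2$ small enough for Proposition~\ref{prop:shrink} with this $V$. The backward orbit of $(y_j,\delta_j)$ meets the level $2\delta_{j+1}$ in a point of $\gamma$. Let $B$ be a ball about this point which the holonomy from $2\delta_{j+1}$ to $1$ maps into $B_{j+1}$. Make the next change with these data. Then $\Phi_{j+1}(K)\subset B_{j+1}$. The support of the change misses $Q_j$. Hence $Q_j\subset Q_{j+1}$, and no later change affects the segments in $Q_j$.

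The sum of the changes converges in $C^\infty$. Each of them vanishes near $t=0$, so the limit field $\cX$ satisfies (i). The sets $B_j$ intersect in a single point $y_*$. Any other point lies outside some $B_j$, which gives (ii). By \eqref{eq:tube} the backward orbit of $(y_*,1)$ approaches $\gamma\times\{0\}$ as $t\to0$. This set is a closed orbit of $\cX$, so it is not reached in finite time, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem $1'$]
Let $\iota(y,t)=(y,2-t)$. Extend the field of Proposition~\ref{prop:limit} to $Y\times[0,2]$ by requiring $\iota_*\cX=-\cX$. The extension is smooth, since $\cX=\pa_t$ near $t=1$. Along $t=2$ it agrees to infinite order with $-X+g_0\pa_t$. As $\sigma_*X=-X$ and $g_0\circ\sigma=g_0$, it defines a smooth vector field on
\[
M=(Y\times\R)\big/\bigl((y,t+2)\sim(\sigma y,t)\bigr).
\]
Its vertical part vanishes only on $K\times\{0\}$. There it equals $X$, so it has no zeros, and all orbits in $K\times\{0\}$ are circles.

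The orbit of a point $(y,0)$ with $y\in O$ reaches the level $t=1$. By the symmetry $\iota$ it goes on to $(y,2)\sim(\sigma y,0)$. Since $\sigma y\in O$ and $\sigma^2$ is the identity, it closes up after at most two turns.

Every orbit which meets $Y\times(0,2)$ crosses the level $t=1$. By Proposition~\ref{prop:limit}(ii) it is one of the closed orbits just described, unless it is the orbit $L$ of $(y_*,1)$. The orbit $L$ stays in $Y\times(0,2)$ and $t$ increases strictly along it, so it is not compact. Its limit sets are $\gamma\times\{0\}$ and $\gamma\times\{2\}$. They coincide in $M$ because $\sigma\gamma=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorems 1 and 2]
Multiplying the manifold and all leaves by the torus $T^{p-1}$, we reduce to the case $p=1$.

For $q=5$, Theorem~1 is Theorem~$1'$. On the $k$-fold cyclic cover $(Y\times\R)/((y,t+2k)\sim(\sigma^ky,t))$ of $M$ the lifted flow has exactly $k$ non-compact orbits, namely the lifts of $L$.

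For $q\ge6$ let $\lambda\ge0$ be a function on $S^{q-5}$ with zero set $C$. Consider the field $\cX+\lambda\,\pa_t$ on $M\times S^{q-5}$, which is tangent to the copies of $M$. Over a point of $C$ it is $\cX$. Over any other point its vertical part is everywhere positive, and it is still reversed by $\iota$. The holonomy from $0$ to $2$ is then the identity, so all orbits in that copy of $M$ are closed. The union of the non-compact orbits is therefore $L\times C$. Taking for $C$ a point, a set of $k$ points, or a convergent sequence of distinct points with its limit gives the remaining assertions.
\end{proof}

\end{document}
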